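\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\F{\mathbb F}
\newcommand\U{\mathrm U}
\newcommand\SU{\mathrm{SU}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Ch{\operatorname{Ch}}
\newcommand\re{\operatorname{Re}}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
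\newcommand\sE{\mathsf E}

\title[Confinement and chiral symmetry breaking for the master field]{Confinement implies chiral symmetry breaking for the master field on $\Z^d$ at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lattice version of the Coleman--Witten theorem. Consider any large-$N$ master field of $\U(N)$ Yang--Mills theory on $\Z^4$, or on $\Z^d$ with $d$ even, for the Wilson action at sufficiently weak coupling. Suppose that it confines, in the sense that the least energy of a gauge-covariant string tends to infinity with the distance between its ends. Then massless overlap quarks have a non-zero chiral condensate, and the eigenvalues of the Dirac operator accumulate at zero with positive density. No rate of divergence and no assumption on the meson spectrum is needed. We verify the hypothesis for $d=2$, where the conclusion is therefore unconditional. For $d=4$ it is a form of the confinement conjecture.

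The proof rests on a subordination flow derived from the loop equation. If the condensate vanishes, the flow produces a nearby Dirac operator with a square-integrable propagator. Confinement makes this propagator decay exponentially, and the chiral anomaly forbids such decay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lattice Yang--Mills theory and the master field}

Let $d\ge2$ and let $L\ge4$ be even. On the torus $(\Z/L\Z)^d$, the $\U(N)$ Yang--Mills measure with Wilson action is
\begin{equation}\label{eq:YM}
d\mu(U)=\frac1{\mathcal Z}\exp\Big(\beta N\sum_p\re\Tr U_p\Big)\prod_e dU_e .
\end{equation}
Here $U_e$ is the matrix on the edge $e$, $U_p$ is the holonomy of the plaquette $p$, and $\beta>0$ is the inverse 't~Hooft coupling. Continuum limits are expected at \emph{weak coupling}, that is, as $\beta\to\infty$. We write $\tr$ for the normalized trace.

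\begin{definition}
A function $W$ on the loops of $\Z^d$ is a \emph{master field} at coupling $\beta$ if, along some sequence $N_j,L_j\to\infty$, one has $\tr U_\ell\to W(\ell)$ in probability for every loop $\ell$. For $d=2$ we also allow boxes with free boundary conditions, and call the resulting limit the \emph{planar master field}.
\end{definition}

At strong coupling, master fields have been constructed and studied for the Wilson action in \cite{Cha19,SZZ23,BCS24,Nis25}. The heat-kernel action is treated by Lemoine \cite{Lem26}, who also obtains an area law and describes the master field as a tracial non-commutative law. We take this description as our starting point and move to weak coupling. We do not address existence there. We prove a statement about every master field.

\subsection{Confinement}

A \emph{string} from $0$ to $x\in\Z^d$ is a finite linear combination $F$ of parallel transports along lattice paths from $0$ to $x$. Let $\nabla_{e,A}$ be the derivative along $U_e\mapsto e^{sA}U_e$, where $A$ runs over a Hilbert--Schmidt orthonormal basis of $\mathfrak u(N)$. The limits
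\begin{equation}\label{eq:energy}
\|F\|_2^2=\lim\E\tr F^*F,\qquad
\cE(F)=\lim\frac1N\sum_{e,A}\E\tr\big[(\nabla_{e,A}F)^*\,\nabla_{e,A}F\big]
\end{equation}
are determined by $W$. We call $\cE(F)$ the \emph{energy} of the string, and set
\[
V(x)=\inf\{\cE(F): F\text{ is a string from $0$ to $x$ and }\|F\|_2=1\}.
\]

\begin{definition}\label{def:conf}
The master field is \emph{confining} if $V(x)\to\infty$ as $|x|\to\infty$.
\end{definition}

In Hamiltonian gauge theory, the same quotient, computed in the vacuum measure, is proportional to the energy of a static quark--antiquark pair dressed by $F$. Its divergence for all dressings is the separation-of-charge criterion of Greensite and Matsuyama \cite{GM17}. Definition~\ref{def:conf} is the space-time version of that criterion: strings are not required to stay in a time slice. Theorem~\ref{thm:examples} below shows that it holds in two dimensions, and in the strong-coupling range in which Cao, Nissim and Sheffield prove the area law \cite{CNS25}.

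\subsection{Chiral symmetry}

Besides confinement and the mass gap, the main non-perturbative prediction for the strong interaction is that chiral symmetry is spontaneously broken. Casher \cite{Cas79} argued that this is a consequence of confinement. Coleman and Witten \cite{CW80} gave the classical large-$N$ argument. They assume that the large-$N$ limit exists and confines, so that meson correlators have only poles, and they then invoke the anomaly \cite{tH80}. To our knowledge this argument has not been made rigorous in any lattice gauge theory.

The rigorous results closest to it concern other regimes. Salmhofer and Seiler \cite{SS91} proved chiral long-range order for staggered fermions at infinite gauge coupling, for $\U(N)$ with $N\le4$ and $d\ge4$. Fabbri and Goller \cite{FG26} treat Gross--Neveu models, which have no gauge field. For large-$N$ gauge theory there is numerical evidence in four dimensions \cite{NN04} and a physical derivation in two \cite{Zhi85}.

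We use Neuberger's overlap operator \cite{Neu98}, which has an exact chiral symmetry \cite{Lus98} and the correct anomaly. Let $d$ be even, let $n=2^{d/2}$, and let $\gamma_1,\dots,\gamma_d,\gamma_*\in M_n(\C)$ be anticommuting Hermitian unitaries. In a master field, the covariant shifts become unitaries $U_1,\dots,U_d$ in a tracial von Neumann algebra $(\cM,\tau)$; see Section~\ref{sec:master}. Put $\varphi=\tr\otimes\tau$ on $M_n(\cM)$, and
\begin{equation}\label{eq:overlap}
X=1-d+\sum_{\mu=1}^d\Big(\frac{1-\gamma_\mu}2\,U_\mu+\frac{1+\gamma_\mu}2\,U_\mu^*\Big),\qquad u=X(X^*X)^{-1/2}.
\end{equation}
The overlap operator of mass $m\in(0,1)$ is $D_m=1-(1-m)u$. Let $\rho$ be the spectral distribution of the unitary $u$, written in the angle $\theta\in(-\pi,\pi]$. The \emph{chiral condensate} is
\begin{equation}\label{eq:Sigma}
\Sigma(m)=\varphi\big(D_m^{-1}+(D_m^{-1})^*-1\big)=\int\frac{1-(1-m)^2}{|1-(1-m)e^{i\theta}|^2}\,d\rho(\theta).
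\end{equation}
Up to normalization, this is $\langle\bar\psi\psi\rangle/N$ with its contact term removed. As usual in the 't~Hooft limit, the quarks do not act back on the gauge field. Chiral symmetry is \emph{broken} if $\Sigma(m)$ stays away from $0$ as $m\downarrow0$.

\subsection{Main results}

\begin{theorem}[Confinement implies chiral symmetry breaking]\label{thm:main}
Let $d\ge2$ be even. There is $\beta_0(d)<\infty$ such that the following holds for every $\beta\ge\beta_0(d)$ and every master field at coupling $\beta$. The operator $X$ is invertible and $\limsup_{m\downarrow0}\Sigma(m)<\infty$. If the master field is confining, then
\[
\liminf_{m\downarrow0}\Sigma(m)>0 .
\]
\end{theorem}

Equivalently, at every weak coupling either chiral symmetry is broken, or a quark and an antiquark can be taken arbitrarily far apart at bounded cost. The theorem gives the accumulation of Dirac eigenvalues predicted by Banks and Casher \cite{BC80}, and the $1/m$ divergence of the pion susceptibility that signals a Goldstone boson.

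\begin{corollary}\label{cor:BC}
For a confining master field as in Theorem~\ref{thm:main}, there are $c,C>0$ such that, for small $\theta,m>0$,
\[
c\,\theta\le\rho([-\theta,\theta])\le C\theta,\qquad \frac cm\le\varphi\big((D_m^*D_m)^{-1}\big)\le\frac Cm .
\]
\end{corollary}

The second result gives cases in which the hypothesis can be checked.

\begin{theorem}\label{thm:examples}
One has $V(x)\ge c\,|x|_\infty$, with $c=c(d,\beta)>0$, in the following cases:
\begin{enumerate}
\item for every master field, if $d\ge2$ and $\beta<1/(8(d-1))$;
\item for the planar master field, at every $\beta>0$.
\end{enumerate}
In particular, the planar master field breaks chiral symmetry for every $\beta\ge\beta_0(2)$.
\end{theorem}

In four dimensions, Theorem~\ref{thm:main} is an implication. We prove neither that a weak-coupling master field exists nor that it confines; these are the analogues of the two basic assumptions of \cite{CW80}. We also do not know whether Definition~\ref{def:conf} is equivalent to Wilson's area law.

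\subsection{Overview of the proof}

The loop equation says that the master field is invariant under a Langevin semigroup $P_t$. We apply $P_t$ to the quark propagator and write
\[
P_t(D_m^{-1})=(1-w_t)^{-1}.
\]
This defines a contraction $w_t$. For short times, uniformly in $m$, we show that $w_t$ is a quasi-local operator close to $u$, that it fails to be unitary only by $O(m+t\Sigma(m))$, and that $(1-w_t)^{-1}$ has squared $L^2$ norm at most $4/t$. This is modelled on subordination for free convolution with a semicircular law \cite{Bia97}. Here no freeness is available, and the loop equation takes its place.

If the condensate vanishes along a sequence $m\downarrow0$, we obtain a unitary $w$ close to $u$, with the same chiral symmetry and a square-integrable propagator. Differentiating a propagator with respect to one edge cuts it into two propagators. So the energy of the propagator from $0$ to $x$ is bounded by a convolution square. When $V(x)\to\infty$, this gives an inequality in the spirit of \cite{Sim80}, and hence exponential decay.

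Exponential decay forces the Chern number of $\gamma_*w$ to vanish, as in the theory of the quantum Hall effect \cite{BES94,PLB13}. But this number is close to that of $\gamma_*u$, which is the coefficient of the chiral anomaly and is not zero. Weak coupling is used only to make all plaquettes close to the identity in operator norm.

\subsection{Standing conventions}

Let $\F$ be the free group on $U_1,\dots,U_d$. A word is read as a lattice path from the origin, and its \emph{degree} is the endpoint of this path. The \emph{polynomials} are the elements of $M_n\otimes\C[\F]$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the $L^p(\varphi)$ norms, $|A|^2=A^*A$, and $\re A=(A+A^*)/2$. Constants $C_d$ depend only on $d$. Constants $C$ may also depend on $\beta$, but never on $m$ or $t$.

\section{The master field as a tracial algebra}\label{sec:master}

This section isolates the three properties of a master field that we use, and builds the Langevin semigroup from them.

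\subsection{Loop equation and small plaquettes}

Let $\partial_\mu:\C[\F]\to\C[\F]\otimes\C[\F]$ be the derivation given by
\[
\partial_\mu U_\nu=\delta_{\mu\nu}\,1\otimes U_\mu,\qquad \partial_\mu U_\nu^*=-\delta_{\mu\nu}\,U_\mu^*\otimes1 .
\]

\begin{definition}
An \emph{$\varepsilon$-admissible state} is a tracial state $\tau$ on $\C[\F]$, with associated von Neumann algebra $\cM$, such that:
\begin{itemize}
\item[(A1)] $\tau$ vanishes on words of non-zero degree, and is invariant under each of the automorphisms $r_\nu$ that invert $U_\nu$ and fix the other generators;
\item[(A2)] there are $\xi_\mu=-\xi_\mu^*\in\C[\F]$ with $(\tau\otimes\tau)(\partial_\mu P)=\tau(\xi_\mu P)$ for all $P\in\C[\F]$;
\item[(A3)] $\|U_\mu U_\nu-U_\nu U_\mu\|\le\varepsilon$ in $\cM$, for all $\mu,\nu$.
\end{itemize}
\end{definition}

Given a master field, set $\tau(g)=W(g)$ if the path $g$ is closed, and $\tau(g)=0$ otherwise. This is the Eguchi--Kawai encoding \cite{EK82}.

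\begin{proposition}\label{prop:adm}
This $\tau$ is an $\varepsilon$-admissible state with $\varepsilon=9/\sqrt\beta$.
\end{proposition}

\begin{proof}
Positivity follows from $\E\tr F^*F\ge0$ for strings $F$. The trace property and (A1) follow from the invariance of $W$ under translations and reflections.

For (A2), both sides vanish on open words. Let $P$ be closed, let $e$ be the edge from $0$ in direction $\mu$, and integrate $\sum_A\nabla_{e,A}\Tr(AP)$ by parts. Use
\[
\sum_A\Tr(AaAb)=-\Tr a\Tr b,\qquad \sum_A\Tr(Aa)\Tr(Ab)=-\Tr(ab).
\]
Dividing by $N^2$ and passing to the limit gives (A2) with $\xi_\mu=-\frac\beta2\sum_p(U_p-U_p^*)$, summed over the plaquettes starting with $e$. The occurrences of $U_\mu^{\pm1}$ in $P$ that do not traverse $e$ cut $P$ into two open paths, so they do not contribute to $(\tau\otimes\tau)(\partial_\mu P)$.

For (A3) we use Gaussian domination \cite{FSS76}. Cut the torus into two halves along a pair of hyperplanes bisecting edges, and gauge-fix the cut edges to $1$. Let $a$ collect the edge matrices in the two boundary layers of one half, and let $a'$ collect their mirror images. The joint law of $(a,a')$ is proportional to
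\[
e^{-\beta N|a-a'|_{\rm HS}^2/2}\,d\nu(a)\,d\nu(a')
\]
for a single positive measure $\nu$. The Gaussian has a positive Fourier transform, so replacing $a-a'$ by $a-a'-h$ cannot increase the total mass. Hence
\[
\E\, e^{\beta N\langle h,a-a'\rangle}\le e^{\beta N|h|_{\rm HS}^2/2}.
\]
For a boundary edge $e$ and unit vectors $v,v'$, it follows that $\re\langle v,(a_e-a'_e)v'\rangle>s$ has probability at most $e^{-\beta Ns^2/2}$. A $\frac14$-net of the unit sphere of $\C^N$ with at most $9^{2N}$ points gives
\[
\mathbb P(\|a_e-a'_e\|>2s)\le9^{4N}e^{-\beta Ns^2/2},
\]
which tends to $0$ for $s^2=18/\beta$. Since $\|a_e-a_e'\|=\|U_p-1\|$ for the corresponding cut plaquette, the limiting spectral law of $U_p$ is supported in $\{|z-1|\le9/\sqrt\beta\}$. This is (A3).

For the planar master field, the plaquette law is that of the one-plaquette model. For $\beta>1$ it is supported in $\{|z-1|\le2/\sqrt\beta\}$ \cite{GW80,HP00}, and for $\beta\le1$ there is nothing to prove.
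\end{proof}

\subsection{Differential calculus}

Fix an admissible state. Let $\cN=M_n(\cM)$ and $\sE=\mathrm{id}\otimes\tau:\cN\to M_n$. By (A1), the torus acts on $\cN$ by $U_\mu\mapsto e^{ik_\mu}U_\mu$ and preserves $\varphi$. We write $\delta_\mu$ for the generators of this action, and $F(x)$ for the Fourier component of $F$ of degree $x$. Thus $\|F(x)\|\le\|F\|$ and $\|F\|_2^2=\sum_x\|F(x)\|_2^2$.

Extend $\partial_\mu$ to polynomials, with tensor products taken over $M_n$. It takes values in the Hilbert bimodule with inner product $\langle a\otimes b,c\otimes e\rangle=\varphi(b^*\sE(a^*c)e)$, in which
\begin{equation}\label{eq:tensor}
\|a\otimes b\|\le\sqrt n\,\|a\|_2\|b\|_2 .
\end{equation}
If $\partial_\mu F=\sum a\otimes b$, then $\partial_\mu F^*=-\sum b^*\otimes a^*$. For a string $F$, the energy in \eqref{eq:energy} is
\[
\cE(F)=\sum_\mu\|\partial_\mu F\|^2 .
\]
Indeed, terms coming from distinct edges have left factors of distinct degrees, and so are orthogonal. We use this formula to define $\cE$ and $V$ for any admissible state.

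For $\partial_\mu F=\sum a\otimes b$, $\partial_\mu G=\sum c\otimes e$ and $Y\in\cN$, define
\begin{align*}
\Gamma(F,Y,G)&=-\sum_\mu\sum a\,\sE(bYc)\,e,\\
\cL G&=\sum_\mu\sum\Big(c\,\xi_\mu e-(\mathrm{id}\otimes\sE)(\partial_\mu c)\,e-c\,(\sE\otimes\mathrm{id})(\partial_\mu e)\Big).
\end{align*}
The operator $\cL$ is the large-$N$ Langevin generator; for example, $\cL U_\mu=(\xi_\mu-1)U_\mu$. The definitions give
\begin{gather}
\cL(FG)=(\cL F)G+F\cL G+2\Gamma(F,1,G),\label{eq:product}\\
\Gamma(F_1F_2,Y,G)=\Gamma(F_1,F_2Y,G)+F_1\Gamma(F_2,Y,G),\label{eq:Leibniz}\\
\Gamma(F,Y,G)^*=\Gamma(G^*,Y^*,F^*),\qquad
\varphi\big(\Gamma(F^*,Y,G)Y'\big)=\sum_\mu\langle\partial_\mu F,\,Y(\partial_\mu G)Y'\rangle.\label{eq:pairing}
\end{gather}

Apply (A2) entrywise to $P=eFc$. This shows that every $c\otimes e$ with polynomial factors is in the domain of $\partial_\mu^*$, and that $\sum_\mu\partial_\mu^*\partial_\mu G=-\cL G$ for polynomials $G$. In particular, $\partial=(\partial_\mu)$ is a well-defined closable derivation on $L^2$, as in \cite{Voi98,Dab10}.

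We use the following theorem \cite{Sau90,DL92}: if $\partial$ is a closable real derivation on a tracial von Neumann algebra, then $e^{-t\partial^*\bar\partial}$ is a semigroup of unital, trace-preserving, completely positive maps. From now on $\cL$ denotes $-\partial^*\bar\partial$, and $P_t=e^{t\cL}$. The maps $P_t$ act entrywise on $\cN$. They are contractions in operator norm, commute with the adjoint, and satisfy $\sE P_t=\sE$.

\section{The overlap operator}\label{sec:overlap}

We prove here the three facts about $u$ that are needed later. It is quasi-local, its low modes couple non-degenerately to the gauge field, and it has a non-zero Chern number. Throughout, $\tau$ is $\varepsilon$-admissible and $\varepsilon$ is small, depending only on $d$.

\subsection{Low modes}

Put $\Delta=\sum_\mu|U_\mu-1|^2$.

\begin{lemma}\label{lem:low}
One has $\frac12\le X^*X\le4d^2$. The operator $u$ is unitary and $\gamma_*u\gamma_*=u^*$. If $\varepsilon\le\delta\le1$ and $\|w-u\|\le\delta$, then
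\begin{equation}\label{eq:low}
\Delta\le C_d\delta+C_d\delta^{-1}|1-w|^2,\qquad \Delta\le C_d\delta+C_d\delta^{-1}|1-w^*|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound on $X^*X$ follows from \eqref{eq:overlap}. The lower bound is that of \cite{HJL99}. With $b_\mu=\frac12|U_\mu-1|^2$, expanding the product gives $X^*X=1+\sum_{\mu\ne\nu}b_\mu b_\nu$ up to commutators. Each $b_\mu b_\nu$ is within $C_d\varepsilon$ of the positive operator $\frac14|(U_\mu-1)(U_\nu-1)|^2$. Hence $|X|\ge1-C_d\varepsilon$.

Since $\gamma_*X$ is self-adjoint and invertible, $\gamma_*u=\operatorname{sign}(\gamma_*X)$. This gives the properties of $u$. Finally $\re X=1-\Delta/2$ and $X=u|X|$, so
\[
\tfrac12\Delta=1-|X|+\re\big((1-u)|X|\big)\le C_d\varepsilon+\delta^{-1}|1-u|^2+C_d\delta .
\]
Now use $|1-u|^2\le2|1-w|^2+2\delta^2$, and the same inequality for the adjoints.
\end{proof}

\subsection{Quasi-local operators}

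Put $\lambda=4d^2$, $q=1-1/(2\lambda)$ and $Z=q^{-1}(1-X^*X/\lambda)$. Then $0\le Z\le1$ and
\begin{equation}\label{eq:series}
u=\lambda^{-1/2}X(1-qZ)^{-1/2}.
\end{equation}
The \emph{letters} are $U_\mu$, $U_\mu^*$ and $Z$. A \emph{monomial of length $k$} is a product of $k$ letters interleaved with contractions in $M_n$. For $R>1$, let $\cA_R\subset\cN$ be the Banach $*$-algebra with norm
\[
\|F\|_{(R)}=\inf\Big\{\sum_j|c_j|R^{k_j}: F=\sum_jc_jg_j,\ g_j\text{ a monomial of length }k_j\Big\}.
\]
By \eqref{eq:series}, $\|u\|_{(R)}$ is bounded in terms of $d$ and $R$ for $R<1/q$.

Monomials of a given length span a finite-dimensional space. Hence closed balls of $\cA_R$ are compact in $\cA_{R'}$ for $1<R'<R$, and in operator norm. In particular, on such balls these topologies agree.

The operations $\delta_\mu$, $\partial_\mu$, $\cL$ and $\Gamma$ can be applied term by term to the series in $\cA_R$, because they produce factors that are polynomial in the length. The results do not depend on the series chosen, by closedness and \eqref{eq:pairing}.

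\begin{lemma}\label{lem:algebra}
For $R'<R$ in a fixed compact subset of $(1,\infty)$, there are $C,\kappa$ such that
\begin{equation}\label{eq:Gamma-bound}
\|\Gamma(F,Y,G)\|_{(R)}\le C\|F\|_{(R)}\|G\|_{(R)}\|Y\|_1,\qquad
\|\cL F\|_{(R')}\le\frac{\kappa\,\|F\|_{(R)}}{e\log(R/R')}.
\end{equation}
Moreover $\|P_tF\|_{(R')}\le2\|F\|_{(R)}$ whenever $2\kappa t\le\log(R/R')$.
\end{lemma}

\begin{proof}
Let $g,g'$ be monomials of lengths $k,l$. Then $\Gamma(g,Y,g')$ is a sum over a differentiated letter $i$ of $g$ and a differentiated letter $j$ of $g'$. The letters after $i$ and before $j$ lie inside $\sE$, and $\|\sE(bYc)\|\le n\|Y\|_1$ for contractions $b,c$. So this term has norm at most $CR^{i}R^{l-j}\|Y\|_1$. Summing the two geometric series gives the first bound.

By \eqref{eq:product}, $\cL g$ has $k$ terms in which $\cL$ hits one letter, each of norm at most $CR^k$. It also has one term for each pair $i<j$, of norm at most $CR^{k-(j-i)}$. Thus $\|\cL g\|_{(R)}\le\kappa kR^k$. The second bound follows from $k(R'/R)^k\le1/(e\log(R/R'))$.

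Applying it $j$ times, with equal ratios of radii, gives
\[
\frac{t^j}{j!}\|\cL^jF\|_{(R')}\le\frac{j^j}{e^jj!}\Big(\frac{\kappa t}{\log(R/R')}\Big)^j\|F\|_{(R)}\le2^{-j}\|F\|_{(R)}.
\]
So the exponential series converges. Its sum is $P_tF$, because $\cL$ is self-adjoint.
\end{proof}

Take the compact set to be $[q^{-1/8},q^{-3/4}]$. Put $R_t=q^{-1/2}e^{-2\kappa t}$ and $\|\cdot\|_{[t]}=\|\cdot\|_{(R_t)}$. We only consider times $t$ with $R_t\ge q^{-1/4}$. Then
\begin{equation}\label{eq:Pt}
\|P_{t-s}F\|_{[t]}\le2\|F\|_{[s]}\quad(s\le t),\qquad \|P_tu-u\|_{[t]}\le Ct .
\end{equation}

\subsection{The quark--gluon vertex}

\begin{lemma}\label{lem:vertex}
Let $F,G\in\cN$, with $F\ge0$ and $\sE(F)=\sigma1$. Then
\[
\varphi\big(G^*\Gamma(u^*,F,u)G\big)\ge\tfrac12\sigma\|G\|_2^2-C_d\Big(\varphi(F\Delta)\|G\|_2^2+\sigma\,\varphi(G^*\Delta G)\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pairing}, the left side equals $\sum_\mu\|F^{1/2}(\partial_\mu u)G\|^2$. We keep only the term $\mu=1$. Differentiating \eqref{eq:series} gives $\partial_1u=\sum_jc_j\,a_j\otimes b_j$, where $a_j,b_j$ are monomials of total length $k_j$ and $\sum_j|c_j|(1+k_j)\le C_d$.

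Let $\bar a\in M_n$ be the value of the expression $a$ when every $U_\mu$ is replaced by $1$. If $a$ is a monomial, $\bar a$ is a contraction. Replace the letters of $a_j$ by their values one at a time, starting from the left. Since the $U_\mu$ commute with $M_n$, this gives
\[
\|F^{1/2}(a_j-\bar a_j)\|_2\le C_dk_j\,\varphi(F\Delta)^{1/2}.
\]
Starting from the right, we get in the same way $\|(b_j-\bar b_j)G\|_2\le C_dk_j\,\varphi(G^*\Delta G)^{1/2}$.

The matrix $\sum_jc_j\bar a_j\bar b_j$ is $-i\partial_{k_1}u$ at $k=0$, for the scalar field $U_\mu=e^{ik_\mu}$. For this field $X=1-i\sum_\mu\gamma_\mu k_\mu+O(k^2)$ and $X^*X=1+O(k^4)$, so the matrix equals $-\gamma_1$. By \eqref{eq:tensor},
\[
\|F^{1/2}(\partial_1u)G+F^{1/2}\otimes\gamma_1G\|\le C_d\Big(\varphi(F\Delta)^{1/2}\|G\|_2+\sigma^{1/2}\varphi(G^*\Delta G)^{1/2}\Big).
\]
Finally, $\|F^{1/2}\otimes\gamma_1G\|^2=\sigma\|G\|_2^2$, and $\|v\|^2\ge\frac12\|v'\|^2-\|v+v'\|^2$ for any two vectors.
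\end{proof}

\subsection{The anomaly}

For a self-adjoint unitary $J\in\cN$ that is smooth for the torus action, define
\[
\Ch(J)=\sum_{\pi\in S_d}\operatorname{sgn}(\pi)\,\varphi\big(J\,\delta_{\pi(1)}J\cdots\delta_{\pi(d)}J\big).
\]
Up to a constant, this is the non-commutative Chern number \cite{BES94,PLB13}. It is Lipschitz on bounded subsets of each $\cA_R$.

It is also constant along smooth paths $J_r$. Indeed, after integration by parts, its derivative is a multiple of
\[
\sum_\pi\operatorname{sgn}(\pi)\,\varphi(\dot J\,\delta_{\pi(1)}J\cdots\delta_{\pi(d)}J).
\]
Each of the $d+1$ factors anticommutes with $J$. Since $d+1$ is odd, the trace vanishes.

\begin{lemma}\label{lem:anomaly}
If $\varepsilon$ is small enough, depending only on $d$, then $\Ch(\gamma_*u)\ne0$.
\end{lemma}

\begin{proof}
Consider first the flat state, in which $U_\mu=e^{ik_\mu}$ with $k$ uniform on the torus $\mathbb T^d$. Then
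\[
\gamma_*u=\frac{v_0\gamma_*-i\sum_\mu v_\mu\gamma_*\gamma_\mu}{|v|},\qquad
v_0=1-\sum_\mu(1-\cos k_\mu),\quad v_\mu=\sin k_\mu .
\]
The $d+1$ matrices $\gamma_*$ and $-i\gamma_*\gamma_\mu$ anticommute, and their product is a non-zero scalar. Therefore $\Ch(\gamma_*u)$ is a non-zero constant times the degree of $v/|v|:\mathbb T^d\to S^d$. The point $(1,0,\dots,0)$ has the single preimage $k=0$, which is regular. So the degree is $\pm1$.

In general, insert \eqref{eq:series} in the definition of $\Ch$. This gives a series of traces of fixed polynomials, which converges uniformly over all $\varepsilon$-admissible states and the flat state. Open words have trace $0$ in all these states. A closed word $g$ is a product of conjugates of commutators of the generators, so $|\tau(g)-1|\le C(g)\varepsilon$ by (A3). Thus $\Ch(\gamma_*u)$ tends to its flat value as $\varepsilon\to0$, uniformly in the state.
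\end{proof}

\section{The subordination flow}\label{sec:flow}

In this section we follow the quark propagator along the Langevin semigroup. Confinement is not used.

\subsection{The flow equations}

Fix $m\in(0,1)$, and put $\sigma=\Sigma(m)>0$ and $b=1-(1-m)^2$. Define
\[
G_t=P_t(D_m^{-1}),\qquad F_t=G_t+G_t^*-1=P_tF_0 .
\]
We have $F_0=b\,G_0^*G_0\ge b/4$. Hence $F_t\ge b/4$ and $\|G_t\|\le1/m$ for all $t$. In particular $\re G_t\ge\frac12$, so $G_t$ is invertible. Set
\[
w_t=1-G_t^{-1},\qquad B_t=1-w_t^*w_t .
\]
Then $w_0=(1-m)u$, $B_0=b$, and
\begin{equation}\label{eq:FB}
F_t=G_t^*B_tG_t,\qquad \gamma_*w_t\gamma_*=w_t^* .
\end{equation}
The first identity gives $B_t\ge bm^2/4$. So $\|w_t\|\le1-c_m$ for all $t$, with $c_m>0$.

We also have
\begin{equation}\label{eq:scalar}
\sE(F_t)=\sigma1,\qquad \|F_t\|_1=\sigma .
\end{equation}
Since $\sE P_t=\sE$, it suffices to check this at $t=0$. The operator $X$, and hence $F_0$, is fixed by the reflection $r_\nu$ followed by conjugation by $\gamma_*\gamma_\nu$. By (A1), $\sE(F_0)$ commutes with all the matrices $\gamma_*\gamma_\nu$. These generate $M_n$.

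\begin{lemma}\label{lem:local}
Suppose that $\|w_{t_*}\|_{[t_*]}\le K$. There is $h=h(K,m)>0$ such that, for $t\in[t_*,t_*+h]$, one has $\|w_t\|_{[t]}\le3K$ and
\begin{align}
\dot w&=\cL w+2\Gamma(w,G,w),\label{eq:w}\\
\dot B&=\cL B+2\Gamma(w^*,F,w)+4\re\Gamma(B,G,w).\label{eq:B}
\end{align}
\end{lemma}

\begin{proof}
Consider norm-continuous paths $v$ on $[t_*,t_*+h]$ with $\|v_t\|_{[t]}\le3K$ and $\|v_t\|\le1-c_m/2$, and the map sending $v$ to
\[
t\longmapsto P_{t-t_*}w_{t_*}+2\int_{t_*}^tP_{t-s}\Gamma\big(v_s,(1-v_s)^{-1},v_s\big)\,ds .
\]
By \eqref{eq:Gamma-bound} and \eqref{eq:Pt}, for small $h$ this map preserves the set of such paths and is a contraction for $\sup_t\|\cdot\|_{[t]}$. Its fixed point $v$ satisfies $\dot v=\cL v+2\Gamma(v,H,v)$, where $H=(1-v)^{-1}$.

Apply \eqref{eq:product} to each term of $H=\sum_kv^k$. The resulting series converges in norm because $\|v\|<1$. So $H$ is in the domain of $\cL$, and
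\[
\cL H=H(\cL v)H+2H\Gamma(v,H,v)H=H\dot vH=\dot H .
\]
Thus $H_t=P_{t-t_*}G_{t_*}=G_t$. This proves $v=w$ and \eqref{eq:w}.

Next, \eqref{eq:w} and \eqref{eq:product} give
\[
\dot B=\cL B+2\Gamma(w^*,1,w)-4\re\big(w^*\Gamma(w,G,w)\big).
\]
By \eqref{eq:Leibniz} and the identity $wG=G-1$,
\[
w^*\Gamma(w,G,w)=-\Gamma(B,G,w)-\Gamma(w^*,G-1,w).
\]
Since $1+(G-1)+(G^*-1)=F$, this proves \eqref{eq:B}.
\end{proof}

\subsection{Estimates uniform in the mass}

The source term in \eqref{eq:B} has size $\sigma$. Comparing it with the conserved quantity $\varphi(G_t^*B_tG_t)=\sigma$ gives a bound on $G_t$ in which $\sigma$ cancels.

\begin{proposition}\label{prop:flow}
If $\varepsilon$ is small enough, depending only on $d$, there are $t_0,m_0,C>0$ such that, for $0<t\le t_0$ and $0<m\le m_0$,
\begin{equation}\label{eq:flow}
\|w_t-u\|_{[t]}\le C(m+\sqrt t),\qquad \|B_t\|\le b+C\sigma t,\qquad \|G_t\|_2^2\le\frac4t .
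\end{equation}
\end{proposition}

\begin{proof}
Let $K=\|u\|_{[0]}+1$. Suppose that \eqref{eq:w} and \eqref{eq:B} hold on $[0,t]$, and that
\begin{equation}\label{eq:boot}
\|w_s\|_{[s]}\le3K,\qquad s\|G_s\|_2^2\le8\qquad(s\le t).
\end{equation}
We show that, if $t_0$ and $m_0$ are small, then \eqref{eq:flow} holds at time $t$ and $\|w_t\|_{[t]}\le K$. This suffices. Indeed, $w_s$ and $G_s$ are norm-continuous and balls of $\cA_R$ are norm-closed. By Lemma~\ref{lem:local}, the set of times up to which these improved bounds hold is then open and closed in $[0,t_0]$, and it contains $0$.

\emph{Step 1: the operator $w_t$.} Duhamel's formula for \eqref{eq:w}, together with \eqref{eq:Gamma-bound} and \eqref{eq:Pt}, gives
\[
\|w_t-u\|_{[t]}\le C(m+t)+C\int_0^t\|G_s\|_2\,ds\le C(m+\sqrt t).
\]
The same holds at all earlier times. For small $t_0,m_0$ the right side is at most $1$.

\emph{Step 2: the defect $B_t$.} Constants are annihilated by $\cL$ and by $\partial$. So \eqref{eq:B} gives
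\begin{equation}\label{eq:duhamel}
B_t-b=\int_0^tP_{t-s}\Big(2\Gamma(w_s^*,F_s,w_s)+4\re\Gamma(B_s-b,G_s,w_s)\Big)ds .
\end{equation}
Let $y=\sup_{s\le t}\|B_s-b\|_{[s]}$, which is finite. By \eqref{eq:scalar} and \eqref{eq:boot}, $y\le C\sigma t+C\sqrt t\,y$. Hence $y\le C\sigma t$ for small $t_0$, which gives the second bound in \eqref{eq:flow}.

The last term of \eqref{eq:duhamel} therefore contributes $O(\sigma t^{3/2})$. In the first term, replacing $w_s$ by $u$ costs $O(\sigma t(m+\sqrt t))$. Removing $P_{t-s}$ then costs $O(\sigma t^2)$, because $\|P_rY-Y\|\le r\|\cL Y\|$. Thus, in operator norm,
\begin{equation}\label{eq:Bexp}
B_t=b+2\int_0^t\Gamma(u^*,F_s,u)\,ds+O\big(\sigma t(m+\sqrt t)\big).
\end{equation}

\emph{Step 3: the propagator.} Let $\chi=\|G_t\|_2^2$. Fix $\delta>0$, assume $\varepsilon\le\delta$, and take $t_0,m_0$ so small that $\|w_s-u\|\le\delta$ for $s\le t$. By \eqref{eq:FB}, $\varphi(F_s|1-w_s^*|^2)=\varphi(B_s)$. Also $(1-w_t)G_t=1$. So \eqref{eq:low} gives
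\[
\varphi(F_s\Delta)\le C_d\delta\sigma+C(b+\sigma t),\qquad \varphi(G_t^*\Delta G_t)\le C_d\delta\chi+C .
\]
Choose $\delta$ small, depending only on $d$. Lemma~\ref{lem:vertex} and \eqref{eq:scalar} then yield
\[
\varphi\big(G_t^*\Gamma(u^*,F_s,u)G_t\big)\ge\tfrac38\sigma\chi-C(b+\sigma t)\chi-C\sigma .
\]
Insert \eqref{eq:Bexp} in $\sigma=\varphi(G_t^*B_tG_t)$. We obtain
\[
\sigma\ge b\chi(1-Ct)+\sigma t\chi\Big(\tfrac34-C(m+\sqrt t)\Big)-C\sigma t .
\]
For small $t_0,m_0$, the right side is at least $\frac12\sigma t\chi-\sigma$. Since $\sigma>0$, this gives $t\chi\le4$.
\end{proof}

\section{Confinement and the condensate}\label{sec:conf}

We now use confinement to turn square-integrability into exponential decay. We then prove the main results.

\subsection{Localization of the propagator}

\begin{lemma}\label{lem:decay}
Assume that $V(x)\to\infty$. Let $w\in\cA_R$ be a contraction, with $R>1$. Put $H_r=(1-rw)^{-1}$, and suppose that $\|H_r\|_2^2\le\chi$ for all $r\in[0,1)$. Then there is $a>0$ such that
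\[
\sum_xe^{a|x|}\|H_r(x)\|_2^2\le4\chi\qquad\text{for all }r\in[0,1).
\]
\end{lemma}

\begin{proof}
Put $p(x)=\|H_r(x)\|_2^2$. The Neumann series shows that $H_r$ is in the domain of $\bar\partial$, with $\partial_\mu H_r=rH_r(\partial_\mu w)H_r$.

A monomial of length $k$ has Fourier components only at distance at most $2k$ from the origin, and each of them is a contraction. We can therefore write $\partial_\mu w=\sum_jc_j\,a_j\otimes b_j$, where $a_j,b_j$ are homogeneous contractions whose degrees add up to $z_j$, and where $\sum_j|c_j|e^{a_0|z_j|}<\infty$ for some $a_0>0$.

The component of $H_ra_j\otimes b_jH_r$ of total degree $x$ is
\[
\sum_yH_r(y)a_j\otimes b_jH_r(x-y-z_j).
\]
The terms are orthogonal, since their left factors have distinct degrees. By \eqref{eq:tensor}, the squared norm of the sum is at most $n\,(p*p)(x-z_j)$. The triangle and Cauchy--Schwarz inequalities now give
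\begin{equation}\label{eq:SL}
V(x)\,p(x)\le\cE\big(H_r(x)\big)\le(k*p*p)(x).
\end{equation}
Here $k\ge0$ does not depend on $r$, and $M:=\sum_ze^{a_0|z|}k(z)<\infty$. The first inequality is the definition of $V$, applied entrywise and extended to the domain of $\bar\partial$ by closure.

Choose $\ell\ge1$ such that $V(x)>8M\chi$ for $|x|>\ell$, and put $a=\min(a_0,\ell^{-1}\log2)$. For $0\le s\le a$ and $j\ge1$, let
\[
\Phi(s)=\sum_xe^{s\min(|x|,j)}p(x).
\]
The weight is bounded and submultiplicative. Treating $|x|\le\ell$ and $|x|>\ell$ separately, \eqref{eq:SL} gives
\[
\Phi(s)<2\chi+\frac{\Phi(s)^2}{8\chi}.
\]
Hence $\Phi(s)\ne4\chi$. As $\Phi$ is continuous and $\Phi(0)\le\chi$, we conclude that $\Phi(a)<4\chi$. Now let $j\to\infty$.
\end{proof}

\begin{lemma}\label{lem:trivial}
In the setting of Lemma~\ref{lem:decay}, suppose also that $w$ is unitary and $\gamma_*w\gamma_*=w^*$. Then $\Ch(\gamma_*w)=0$.
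\end{lemma}

\begin{proof}
For $0\le r<1$, put $J_r=\gamma_*(w-r)(1-rw)^{-1}$. This is a smooth path of self-adjoint unitaries starting at $\gamma_*w$, so $\Ch(J_r)=\Ch(\gamma_*w)$. For $r>0$,
\[
J_r=\gamma_*\Big(-\frac1r+\frac{1-r^2}r\,H_r\Big).
\]
By Lemma~\ref{lem:decay}, for $r\ge\frac12$ and $x\ne0$ we have $\|J_r(x)\|_2\le C'(1-r)e^{-a|x|/2}$, with $C'$ independent of $r$. We also have $\|J_r(x)\|\le1$. Interpolating between these bounds,
\[
\|\delta_\mu J_r\|_d\le\sum_{x\ne0}|x|\,\|J_r(x)\|_2^{2/d}\le C''(1-r)^{2/d}.
\]
By H\"older's inequality, $\Ch(J_r)\to0$ as $r\uparrow1$.
\end{proof}

\subsection{Proof of the main theorem}

We prove a more general statement, in which the action enters only through (A2).

\begin{theorem}\label{thm:general}
For every even $d\ge2$ there is $\varepsilon_0(d)>0$ such that every $\varepsilon_0$-admissible state satisfies $\limsup_{m\downarrow0}\Sigma(m)<\infty$. If moreover $V(x)\to\infty$, then $\liminf_{m\downarrow0}\Sigma(m)>0$.
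\end{theorem}

\begin{proof}
Take $\varepsilon_0$ so small that Lemma~\ref{lem:anomaly} and Proposition~\ref{prop:flow} apply. For $m\le m_0$,
\[
\Sigma(m)=\varphi(F_{t_0})\le2\|G_{t_0}\|_2\le4/\sqrt{t_0}.
\]
This is the first claim.

Suppose now that $V(x)\to\infty$, and that $\Sigma(m_j)\to0$ for some sequence $m_j\downarrow0$. Fix $t\in(0,t_0]$, and let $w^{(j)}$ be the operator $w_t$ at mass $m_j$. By \eqref{eq:flow} and compactness of balls, a subsequence converges in norm to some $w$ with
\[
\|w-u\|_{[t]}\le C\sqrt t .
\]
The second bound in \eqref{eq:flow} gives $w^*w=1$, and \eqref{eq:FB} gives $\gamma_*w\gamma_*=w^*$. In particular $w$ is unitary.

For any contraction $v$ and any $r\in[0,1)$, the identity $1-v=(1-rv)-(1-r)v$ shows that $\|(1-rv)^{-1}(1-v)\|\le2$. The third bound in \eqref{eq:flow} therefore gives $\|(1-rw^{(j)})^{-1}\|_2^2\le16/t$. Letting $j\to\infty$ at fixed $r$, the same bound holds for $w$.

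Lemma~\ref{lem:trivial} now applies, and $\Ch(\gamma_*w)=0$. Since $\Ch$ is Lipschitz on bounded subsets of $\cA_R$ for $R=q^{-1/4}$, it follows that
\[
|\Ch(\gamma_*u)|\le C\sqrt t .
\]
As $t$ is arbitrarily small, $\Ch(\gamma_*u)=0$. This contradicts Lemma~\ref{lem:anomaly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\beta_0=81/\varepsilon_0^2$, and combine Proposition~\ref{prop:adm}, Lemma~\ref{lem:low} and Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BC}]
The bounds on the susceptibility follow from $\Sigma(m)=b\,\varphi((D_m^*D_m)^{-1})$ and $m\le b\le2m$.

The kernel in \eqref{eq:Sigma} is comparable to $m/(m^2+\theta^2)$. So the upper bound on $\Sigma$ gives $\rho([-\theta,\theta])\le C\theta$. By dyadic summation, the region $|\theta|>Am$ then contributes at most $C/A$ to $\Sigma(m)$. For large fixed $A$, the lower bound on $\Sigma$ gives $\rho([-Am,Am])\ge cm$.
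\end{proof}

\begin{remark}
The quantity $\Sigma(m)$ is the limit of the corresponding expected normalized traces on the finite lattices. Indeed, the limiting spectral law of $\gamma_*X$ has a gap at $0$. So $\operatorname{sign}(\gamma_*X)$ is approximated by polynomials in the normalized Hilbert--Schmidt norm, and $D_m^{-1}$ is a norm-convergent series in $u$. The limits are thus taken in the physical order, with $m\downarrow0$ last.
\end{remark}

\subsection{Confining master fields}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
We use the slicing of Durhuus and Fr\"ohlich \cite{DF80}. Let $F$ be a string from $0$ to $x$, and choose $\mu$ with $|x_\mu|=|x|_\infty$. There are $|x|_\infty$ disjoint layers of edges in direction $\mu$ that separate $0$ from $x$. Multiplying all matrices of one layer by $\omega=e^{2\pi i/N}$ preserves the measure and multiplies $F$ by $\omega^{\pm1}$. It suffices to show that each layer contributes at least $c\|F\|_2^2$ to $\cE(F)$. We condition on all edges outside the layer.

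\emph{Case (1).} Write the matrices of the layer as $z_eV_e$, with $z_e\in\U(1)$ and $V_e\in\SU(N)$, and condition also on the $z_e$. The $V_e$ then form an $\SU(N)$ sigma model in $\U(N)$-valued external fields. By \cite[Section~3]{CNS25}, its Bakry--\'Emery curvature is at least $N(\frac12-4\beta(d-1))$, uniformly in these fields. The entries of $F$ have conditional mean zero, by the symmetry above. The Poincar\'e inequality gives the claim with $c=\frac12-4\beta(d-1)$.

\emph{Case (2).} With free boundary conditions, the law of a loop does not depend on the box containing it, so we fix a box containing $F$. After a gauge transformation depending only on the conditioned edges, the layer is a chain $U_0,\dots,U_K$. Here $U_0$ is Haar distributed, and the increments $h_k=U_kU_{k-1}^*$ are independent, with the one-plaquette law.

Write $U_0=zg_0$ and $h_k=g_k\Lambda_kg_k^*$, with $z\in\U(1)$, $\Lambda_k$ diagonal, and $g_k$ independent Haar elements of $\SU(N)$. Condition on $z$ and on the $\Lambda_k$. The one-plaquette law has a non-degenerate limit \cite{GW80,HP00}. So there is $q_0<1$, independent of the box, such that $|\tr\Lambda_k|^2\le q_0$ for all $k$ with probability tending to $1$. As $F$ is bounded, we may work on this event.

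Let $f$ be the real or imaginary part of an entry of $F$. It has mean zero, by the symmetry $g_0\mapsto\omega g_0$. Put $f_j=\E[f\mid g_0,\dots,g_j]$. The Poincar\'e inequality on $\SU(N)$, applied to the martingale increments, gives
\[
\E f^2\le\frac2N\sum_j\E|\nabla_{g_j}f_j|^2 .
\]
Move $g_j$ in a unit direction of $\mathfrak{su}(N)$. Then $U_j$ moves with velocity $A_jU_j$, where $A_j$ is traceless and $|A_j|_{\rm HS}\le2$. At the same time, move each later $g_k$ with velocity $\frac12A_{k-1}g_k$. This preserves the joint Haar law of the later variables, because $A_{k-1}$ depends only on the earlier ones. The velocity of $U_k$ is then $A_kU_k$, with
\[
A_k=\tfrac12\big(A_{k-1}+h_kA_{k-1}h_k^*\big).
\]
By Schur's lemma, the average of $h_kAh_k^*$ over $g_k$ is $\frac{|\Tr\Lambda_k|^2-1}{N^2-1}A$ for traceless $A$. So the mean of $|A_k|_{\rm HS}^2$ contracts at each step by a factor at most $\vartheta^2=(1+q_0)/2$. By Cauchy--Schwarz,
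\[
|\nabla_{g_j}f_j|\le2\sum_{k\ge j}\vartheta^{k-j}\,\E\big[|\nabla_{U_k}f|^2\bigm|g_0,\dots,g_j\big]^{1/2}.
\]
Young's inequality gives $\E f^2\le\frac8{N(1-\vartheta)^2}\sum_k\E|\nabla_{U_k}f|^2$. This is the claim, with $c=(1-\vartheta)^2/8$.

The last assertion of the theorem follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Concluding remarks}

\subsubsection*{The role of each hypothesis}
The loop equation supplies the noise that regularizes the propagator. Small plaquettes supply the anomaly and the vertex bound. Confinement enters only through \eqref{eq:SL}. This inequality replaces the assumption of \cite{CW80} that meson correlators have only poles.

\subsubsection*{What remains open}
Theorem~\ref{thm:general} applies to any action given by a finite combination of Wilson loops, as soon as its master field is reflection invariant and has small plaquettes. The heat-kernel action of \cite{Lem26} is not of this form and is not covered. It would also be desirable to replace Definition~\ref{def:conf} by the area law, and to bound the condensate from below in terms of the string tension. Finally, the flow equation uses large-$N$ factorization, so the proof gives no conclusion at fixed $N$.

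\end{document}
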